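\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{eg}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\hW}{\widehat W}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
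\DeclareMathOperator{\Dim}{Dim}

\begin{document}

\title[Values of Goldie rank polynomials]{On the values of Goldie rank polynomials for classical Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Joseph conjectured that every Goldie rank polynomial takes the value one at some integral weight, and Brundan proved this in type A. We prove the conjecture for the orthogonal and symplectic Lie algebras, and give a rule for finding the weight. By theta lifting in the stable range, we obtain the same conclusion for the symplectic Lie algebra at metaplectic integral weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main results}

A central problem in the theory of enveloping algebras is to understand the Goldie ranks of primitive quotients. Joseph \cite{J80} showed that, as the infinitesimal character moves through a coset of the weight lattice, these ranks are the values of finitely many polynomials. He computed each polynomial up to a constant factor. With a view to fixing the constants, he conjectured that every Goldie rank polynomial takes the value $1$ at some integral weight (see \cite[Section 1]{Bru}). Brundan proved this in type A \cite[Theorem 1.7]{Bru}. As far as we know, the conjecture has remained open in the other classical types. The purpose of this article is to prove it for all of them.

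\medskip

Let $\g_n$ be $\so_{2n+1}(\C)$, $\fsp_{2n}(\C)$ or $\so_{2n}(\C)$, said to be of type B, C or D. Weights are identified with elements of $\C^n$, and we use the standard positive roots. Write $W_n$ for the Weyl group and $\hW_n$ for the group of signed permutations. The two groups differ only in type D. Put
\[
\Lambda_n:=(\half+\Z)^n\ \text{ in type B},\qquad \Lambda_n:=\Z^n\ \text{ in types C and D}.
\]
All weights in $\Lambda_n$ are integral. Let $L(\xi)$ be the simple module of highest weight $\xi-\rho$. For $x\in W_n$, the Goldie rank polynomial $p_x$ is characterized by
\[
p_x(\lambda)=\text{the Goldie rank of }\ \U(\g_n)/\Ann L(x\lambda)
\]
for all regular dominant integral $\lambda$. It depends only on the left cell $\Gamma$ containing $x$, and is also denoted by $p_\Gamma$.

\begin{introtheorem}\label{A}
In types B, C and D, every Goldie rank polynomial takes the value $1$ at some weight in $\Lambda_n$.
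\end{introtheorem}

\begin{remark}
Losev \cite{Lo15} proved that in the classical types each \emph{two-sided} cell contains a completely prime primitive ideal with integral infinitesimal character. This gives Theorem \ref{A} for at least one left cell in each two-sided cell. Other left cells may contain no completely prime ideal, so the weight in Theorem \ref{A} cannot in general be dominant.
\end{remark}

We now describe the weight. Irreducible representations of $\hW_n$ are identified with bipartitions $\sigma=(\alpha,\beta)$ of $n$, the trivial one being $((n),\emptyset)$. We number the rows of $\sigma$ by
\[
(\sigma_0,\sigma_1,\sigma_2,\sigma_3,\dots):=(\alpha_1,\beta_1,\alpha_2,\beta_2,\dots).
\]

\begin{defn}
A \emph{level} is a nonnegative element of $\Lambda_1$. A box in row $j$ has level $r$ if $j\in\{2r-1,2r\}$. Let $\mu_\sigma\in\Lambda_n$ be the dominant weight whose coordinates are the levels of the boxes of $\sigma$.
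\end{defn}

The polynomial $p_\Gamma$ generates an irreducible representation $\sigma(\Gamma)$ of $\hW_n$. Let $W_{n-1}\subset W_n$ act on the last $n-1$ coordinates. The cell $\Gamma$ restricts to a left cell $\Gamma'$ of $W_{n-1}$ (Section \ref{s:cells}), and we will see that $\sigma(\Gamma')$ is obtained from $\sigma(\Gamma)$ by removing one box.

\begin{defn}\label{d:mu}
Let $r$ be the level of this box. Define $\mu_\Gamma\in\Lambda_n$ recursively by
\[
\mu_\Gamma:=\begin{cases}(r,\mu_{\Gamma'}),&\text{if }p_\Gamma(r,\mu_{\Gamma'})\ne0;\\ (-r,\mu_{\Gamma'}),&\text{otherwise.}\end{cases}
\]
The recursion starts from the empty weight at $n=0$ in types B and C, and from the weight $(0)$ at $n=1$ in type D.
\end{defn}

\begin{introtheorem}\label{B}
For every left cell $\Gamma$ in types B, C and D, we have $p_\Gamma(\mu_\Gamma)=\pm1$.
\end{introtheorem}

Definition \ref{d:mu} does not depend on how the polynomials are normalized. So if $\tilde p$ is any positive multiple of $p_\Gamma$, such as Joseph's Kazhdan--Lusztig expression, then $p_\Gamma=\tilde p/|\tilde p(\mu_\Gamma)|$.

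\begin{eg}
For $\so_7(\C)$ there is a left cell with
\[
p_\Gamma(\xi)=\tfrac13(\xi_1-\xi_2)(\xi_1-\xi_3)(\xi_2-\xi_3)(\xi_1+\xi_2+\xi_3).
\]
Its nonzero values at dominant integral weights are at least $2$. Here $\mu_\Gamma=(\frac32,-\frac12,\frac12)$ and $p_\Gamma(\mu_\Gamma)=-1$.
\end{eg}

Following Barbasch, Ma, Sun and Zhu \cite{BMSZ}, call a weight of $\fsp_{2n}(\C)$ \emph{metaplectic integral} if it lies in $(\half+\Z)^n$. This coset has its own Goldie rank polynomials, indexed by the left cells of the integral Weyl group, which is of type $\mathrm D_n$.

\begin{introtheorem}\label{C}
Every Goldie rank polynomial of $\fsp_{2n}(\C)$ attached to the coset $(\half+\Z)^n$ takes the value $1$ at some metaplectic integral weight.
\end{introtheorem}

\begin{remark}
We do not treat the exceptional Lie algebras, or the other non-integral cosets.
\end{remark}

The guiding idea comes from \cite{BMSZ}. A theta lift adds a column to the nilpotent orbit and a string of consecutive coordinates to the infinitesimal character, while columns of the wrong parity are split off by parabolic induction. We use this twice. First, it yields a multiplicity one ideal at the weight $\mu_\sigma$; the algebras involved are those of Brylinski \cite{Bry}, and the existence of such ideals at some integral weight is due to Losev \cite{Lo15}. Second, a lift in the stable range turns a metaplectic integral ideal into an integral one, which reduces Theorem \ref{C} to Theorem \ref{B}.

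The main work is to carry an arbitrary left cell to $\mu_\sigma$ without creating multiplicities. Definition \ref{d:mu} is modelled on Brundan's weight in type A, whose coordinates are row numbers. The new difficulty is the choice of sign. The negative choice is reached by crossing walls on which the module vanishes, and we show that it is nevertheless realized by an exact functor. We rely on the results of Losev and Ostrik on W-algebras \cite{Lo11,LO,Lo15}, and on a theorem of Chuang and Rouquier \cite{CR}. The translation functors that we use are those studied in \cite{BW,ES}.

\medskip

This article is organized as follows. Section \ref{s:review} reviews cells and W-algebras. Section \ref{s:anchor} constructs the ideal at $\mu_\sigma$. Section \ref{s:functors} contains the lemmas on translation functors, and Section \ref{s:proof} is devoted to the proof of Theorems \ref{A} and \ref{B}. Theorem \ref{C} is proved in Section \ref{s:theta}.

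\section{Review of cells and W-algebras}\label{s:review}

\subsection{Coherent families}\label{s:cells}
A general reference is \cite{Ja}. We omit the index $n$ when it is understood. Let $M(\xi)$ be the Verma module with top $L(\xi)$. For regular dominant $\lambda$, write $[L(x\lambda)]=\sum_y a_{x,y}[M(y\lambda)]$, and define the coherent family
\[
\Psi_x(\xi):=\sum_{y\in W}a_{x,y}[M(y\xi)]\qquad(\xi\in\Lambda).
\]
Let $\xi$ be dominant, with stabilizer $W_\xi$. We say that $x$ \emph{survives} at $\xi$ if it is the longest element of $xW_\xi$. This depends only on the left cell of $x$. If $x$ survives, then $\Psi_x(\xi)=[L(x\xi)]$, and $p_x(\xi)$ is the Goldie rank of $\Ann L(x\xi)$. Otherwise both $\Psi_x(\xi)$ and $p_x(\xi)$ vanish. A simple module \emph{belongs} to a subset of $W$ if it is $L(x\xi)$ for a surviving $x$ in that subset.

The group $W$ acts on the span of the $\Psi_x$ by $(w\Psi)(\xi)=\Psi(w^{-1}\xi)$. The $\Psi_x$ form a Kazhdan--Lusztig basis, and each right cell $\R$ gives a subquotient $[\R]$. The number of elements of $\R$ surviving at $\xi$ is $\dim[\R]^{W_\xi}$. The polynomials $p_\Gamma$ of a two-sided cell are homogeneous of a common degree $m$, also written $m(x)$. They form a basis of the special representation of the cell, and those surviving at $\xi$ form a basis of its $W_\xi$-coinvariants. The special representation occurs once in $[\R]$, and no constituent of $[\R]$ occurs in polynomials of degree less than $m$ \cite{J80,BV82,Lu84}.

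Let $W_I$ be a standard parabolic subgroup. Write $x=u\,x_I$, with $x_I\in W_I$ and $u$ the shortest element of $xW_I$, and call $x_I$ the \emph{restriction} of $x$. Let $\preceq_I$ be the preorder generated by the relations $y\preceq_I x$ when $\Psi_y$ occurs in $w\Psi_x$ for some $w\in W_I$. Its equivalence classes will be called \emph{$I$-pieces}. Each lies in a right cell. We need the following facts \cite{BV83,Ge}.
\begin{itemize}
\item[(C1)] The $I$-pieces are the sets $u\R_I$, with $\R_I$ a right cell of $W_I$. The map $x\mapsto x_I$ identifies the corresponding subquotient with $[\R_I]$, preserving the bases.
\item[(C2)] If $y\preceq_I x$, then $m(y_I)\ge m(x_I)$.
\item[(C3)] The left cell of $x_I$ depends only on the left cell of $x$.
\end{itemize}

\subsection{Bipartitions}
Attach to a bipartition $\sigma$ the sequence
\[
z_j:=\sigma_j-\lceil j/2\rceil\ \text{ in types B and C},\qquad z_j:=\sigma_j-\lfloor j/2\rfloor\ \text{ in type D}.
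\]
This is Lusztig's symbol, and $z_j>z_{j+2}$ for all $j$. Call $\sigma$ \emph{special} if $z_0\ge z_1\ge\cdots$. The bipartitions $\sigma(\Gamma)$ are exactly the special ones, and $\deg p_\Gamma=\sum_j j\sigma_j$. A special bipartition corresponds to one two-sided cell, except that in type D the bipartition $(\alpha,\alpha)$ corresponds to two.

For a right cell $\R$ with special bipartition $\sigma$, put $\widehat\R:=\Ind_W^{\hW}[\R]$. It contains $\sigma$ once, and all its constituents have the same multiset $\{z_j\}$ as $\sigma$ \cite[Chapter 4]{Lu84}.

\begin{defn}
A \emph{swap} of a special bipartition is a bipartition obtained by exchanging $z_{2r}$ and $z_{2r+1}$ for all $r$ in some set of levels. A right cell $\R$ is \emph{ascending} if every constituent of $\widehat\R$ is a swap of its special bipartition.
\end{defn}

The exchange at level $r$ moves $z_{2r}-z_{2r+1}\ge0$ boxes from level $r$ to level $r+1$.

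\begin{lem}\label{l:asc}
Every two-sided cell contains an ascending right cell.
\end{lem}

\begin{proof}
Let $s_1>s_2>\cdots$ be the values that occur exactly once among the $z_j$. Their positions alternate in parity, starting with an even one. The representations carried by cells are exactly the constructible ones \cite{Lu86}, which are given by non-crossing matchings of the $s_i$ \cite{Lu82}. For the cell attached to a matching, the constituents of $\widehat\R$ arise by exchanging matched values between the two rows of the symbol.

Take the matching $(s_1,s_2),(s_3,s_4),\dots$ in types C and D, and $(s_2,s_3),(s_4,s_5),\dots$ in type B. The entries between two matched values form equal adjacent pairs. Exchanging the two values is therefore the swap over an interval of levels.
\end{proof}

For $\xi\in\Lambda_n$ and a bipartition $\tau$, put $\|\xi\|:=\sum_i|\xi_i|$ and $d(\tau,\xi):=\dim\tau^{\hW_\xi}$. If $r$ is a coordinate of $\mu_\tau$, let $\mu_\tau^{(r)}$ be the dominant weight obtained by replacing one coordinate $r$ with $r+1$.

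\begin{lem}\label{l:tab}
\begin{itemize}
\item[(a)] If $\|\xi\|\le\|\mu_\tau\|$, then $d(\tau,\xi)$ equals $1$ for $\xi\in\hW\mu_\tau$, and $0$ otherwise.
\item[(b)] The number $d(\tau,\mu_\tau^{(r)})$ equals the number of removable boxes of level $r$ in $\tau$.
\end{itemize}
\end{lem}

\begin{proof}
By Young's rule, $d(\tau,\xi)$ counts the semistandard fillings of $\tau=(\alpha,\beta)$ by the numbers $|\xi_i|$, with no $0$ in $\beta$. Each entry is at least the level of its box. This gives (a). In (b), exactly one entry exceeds its level. Its box has level $r$ and must be removable.
\end{proof}

Evaluation at $\xi$ is a $\hW_\xi$-invariant functional on $\sigma(\Gamma)$. Hence
\begin{equation}\label{e:van}
p_\Gamma(\xi)=0\qquad\text{if }\xi\in\Lambda_n\text{ and }\|\xi\|<\|\mu_{\sigma(\Gamma)}\|.
\end{equation}

In type D, changing the sign of the last coordinate is an outer automorphism, and it permutes the $p_\Gamma$. If $\xi$ is dominant with last coordinate $0$, this automorphism and $W_\xi$ generate $\hW_\xi$. For such $\xi$, and for all dominant $\xi$ in types B and C, we therefore have:
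\begin{itemize}
\item[(N1)] $\dim\widehat\R^{\hW_\xi}$ elements of $\R$ survive at $\xi$;
\item[(N2)] $d(\sigma,\xi)$ left cells with bipartition $\sigma$ survive at $\xi$, counted up to the outer automorphism in type D.
\end{itemize}
Note that in type D, the weight $\mu_\sigma$ has a zero coordinate whenever $\sigma$ is special and $n\ge1$.

\subsection{W-algebras}
Fix a two-sided cell, with special nilpotent orbit $\cO$. Let $\cW$ be the W-algebra of $\cO$, let $Q$ be the reductive centralizer acting on it, and let $\bar A$ be Lusztig's quotient of $Q$, which is abelian in our setting.

Fix a regular dominant weight in $\Lambda$ as right infinitesimal character. The Bernstein--Gelfand equivalence \cite{BG} then turns modules in category O into Harish-Chandra bimodules, compatibly with projective functors. The right annihilator of a simple bimodule is given by its right cell. We use the following results, which are summarized in \cite[Sections 1.2 and 1.3]{Lo15}.
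\begin{itemize}
\item[(W1)] \cite{Lo11} There is an exact tensor functor $X\mapsto X_\dagger$ from Harish-Chandra bimodules to $Q$-equivariant $\cW$-bimodules. If $X$ is supported on $\overline\cO$, then $\dim X_\dagger$ is its multiplicity along $\cO$.
\item[(W2)] \cite{LO} The simple $\cW$-modules lying over a primitive ideal of the left cell $\Gamma$ form one $Q$-orbit, isomorphic to $\bar A/H_\Gamma$. The subgroup $H_\Gamma$ depends only on $\Gamma$.
\item[(W3)] \cite{LO,Lo15} If $X$ is simple and belongs to $\Gamma\cap\R$, then $X_\dagger$ is a simple equivariant bimodule. It is the sum of the $V\otimes V'^*$ over one $Q$-orbit of pairs $(V,V')$ of simple modules, each pair occurring once. The elements of $\Gamma\cap\R$ correspond to the orbits of such pairs, together with a character of the stabilizer in $\bar A$.
\item[(W4)] \cite{Lo15} The dimension of $V$ equals the Goldie rank of the primitive ideal over which it lies.
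\end{itemize}
Write $H_\R$ for the stabilizer of $V'$ in $\bar A$.

\begin{prop}\label{p:rank}
Let $\R$ be a right cell, and let $x\in\Gamma\cap\R$.
\begin{itemize}
\item[(a)] On the modules whose composition factors belong to $\R$ or to lower right cells, there is an additive function $\rk$ which vanishes on the lower cells and satisfies
\[
\rk\Psi_x(\xi)=[H_\R:H_\R\cap H_\Gamma]\;p_\Gamma(\xi)\qquad(\xi\in\Lambda).
\]
\item[(b)] Let $\lambda$ be regular dominant and let $\theta$ be a projective functor. Suppose that $[\theta L(x\lambda)]=\pm\Psi_x(\mu)$ and $p_\Gamma(\mu)=\pm1$. Then every simple module belonging to $\R$ occurs at most once in $\theta L(x\lambda)$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\rk X:=\dim X_\dagger/([\bar A:H_\R]\dim V')$. The formula in (a) holds for regular dominant $\xi$ by (W2)--(W4). Both sides are polynomials in $\xi$ \cite{Vo}, so it holds for all $\xi$.

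For (b), let $X$ correspond to $L(x\lambda)$. Then $(\theta X)_\dagger=\bigoplus(\theta_\dagger V)\otimes V'^*$, and $Q$ permutes the summands transitively. By (a), $\dim\theta_\dagger V=1$. So the summands are simple bimodules, and $(\theta X)_\dagger$ is a semisimple equivariant bimodule. Let $X'$ be a simple bimodule belonging to $\R$. An equivariant map $(\theta X)_\dagger\to X'_\dagger$ is determined by its restriction to one summand, and $X'_\dagger$ is multiplicity free by (W3). Hence these maps form a space of dimension at most one.
\end{proof}

\section{A multiplicity one ideal with infinitesimal character $\mu_\sigma$}\label{s:anchor}

We record one case of induction of orbits. Let $r$ be a level, and let $\sigma''$ be a special bipartition with orbit $\cO''$. The orbit induced from $\{0\}\times\cO''\subset\gl_{2r+1}\times\g_{n-2r-1}$ has as Springer representation the $j$-induction of $\mathrm{sgn}\otimes\sigma''$ \cite{LS}. Its bipartition $\sigma$ is obtained by adding one box to each of the rows $0,1,\dots,2r$ of $\sigma''$. In particular,
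\begin{equation}\label{e:string}
\mu_\sigma\in\hW\cdot(r,r-1,\dots,-r,\ \mu_{\sigma''}).
\end{equation}

\begin{prop}\label{p:anchor}
Every two-sided cell, with special bipartition $\sigma$, contains a left cell $\Gamma_0$ such that $H_{\Gamma_0}=\bar A$ and $p_{\Gamma_0}(\mu_\sigma)=1$.
\end{prop}

\begin{proof}
It suffices to find a Harish-Chandra bimodule with left infinitesimal character $\mu_\sigma$, whose support has $\overline\cO$ as a component of multiplicity one. Some simple subquotient $X$ then has $\dim X_\dagger=1$. The corresponding $\cW$-module is one-dimensional and $Q$-stable, and we apply (W2) and (W4) to the left annihilator of $X$.

Let $c_1\ge c_2\ge\cdots$ be the column lengths of the Young diagram of $\cO$. Call a length \emph{good} if it is odd in type B, or even in types C and D. Since $\cO$ is special, every other length occurs an even number of times \cite[Section 6.3]{CM}.

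Suppose first that all columns are good. Let $V_0$ be the standard representation, and let $V_0,V_1,\dots$ be alternately orthogonal and symplectic spaces with $\dim V_{i-1}-\dim V_i=c_i$. Brylinski \cite{Bry} performs quantum Hamiltonian reduction along this chain of dual pairs. The result is a quotient of $\U(\g_n)$ whose associated graded algebra is the coordinate ring of the closure of the orbit of the full isometry group. So it has multiplicity one along $\cO$.

Its infinitesimal character is found by applying the correspondence of infinitesimal characters \cite{Pr} to each pair in turn. The $i$-th pair contributes the string
\begin{itemize}
\item $\frac{c_i}2,\frac{c_i}2-1,\dots$, ending at $1$ or $\half$, if $V_{i-1}$ is symplectic;
\item $\frac{c_i}2-1,\frac{c_i}2-2,\dots$, ending at $0$ or $\half$, if $V_{i-1}$ is orthogonal.
\end{itemize}
On the other hand, by the description of the Springer correspondence in \cite[Section 13.3]{Ca}, the column lengths of $\sigma=(\alpha,\beta)$ are as follows:
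\[
\begin{array}{c|c|c}
\text{type}&\alpha&\beta\\ \hline
\mathrm B&(c_2+1)/2,\ (c_4+1)/2,\dots&(c_1-1)/2,\ (c_3-1)/2,\dots\\
\mathrm C&c_2/2,\ c_4/2,\dots&c_1/2,\ c_3/2,\dots\\
\mathrm D&c_1/2,\ c_3/2,\dots&c_2/2,\ c_4/2,\dots
\end{array}
\]
The strings list the levels in these columns, so the infinitesimal character is $\mu_\sigma$.

In general, remove two columns of a length that is not good. This length is $2r+1$ for some level $r$, and what remains is a special orbit $\cO''$. The orbit $\cO$ is induced from $\{0\}\times\cO''$ without any collapse, so the generalized Springer map is birational \cite{Na}. Induce the bimodule already constructed for $\cO''$, tensored with the trivial bimodule of $\gl_{2r+1}$. Parabolic induction multiplies the multiplicity by the degree of the generalized Springer map \cite{Ba}, so the multiplicity is still one. The infinitesimal character is $\mu_\sigma$ by \eqref{e:string}.
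\end{proof}

\begin{cor}\label{c:free}
Let $\R$ be an ascending right cell with special bipartition $\sigma$. Exactly one simple module with infinitesimal character $\mu_\sigma$ belongs to $\R$, and it has $\rk=1$. Moreover $\rk\Psi_x=p_x$ for all $x\in\R$.
\end{cor}

\begin{proof}
A swap $\tau\ne\sigma$ satisfies $\|\mu_\tau\|>\|\mu_\sigma\|$. By Lemma \ref{l:tab} and (N1), exactly one element of $\R$ survives at $\mu_\sigma$. So $\Gamma_0\cap\R$ is a singleton. Since $H_{\Gamma_0}=\bar A$, (W3) shows that $H_\R$ has only one character, and is thus trivial. Now apply Proposition \ref{p:rank}(a).
\end{proof}

\section{Translation functors}\label{s:functors}

Consider the functor of tensoring with the standard representation, and record an infinitesimal character by the multiset of absolute values of its coordinates. For a level $t$, let $E_t$ be the summand that replaces one $t+1$ by $t$, and $F_t$ the summand that replaces one $t$ by $t+1$. These are biadjoint. In type B, let $\mathsf N$ be the summand that leaves the multiset unchanged.

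Let $\mathbb V$ have basis $v_a$ ($a\in\Lambda_1$), so that $\mathbb V^{\otimes n}$ has basis $v_\xi$ ($\xi\in\Lambda_n$). Extend coherent families linearly to $\mathbb V^{\otimes n}$. Define operators on $\mathbb V$ by the following formulas, where $t>0$ and all other basis vectors are killed:
\begin{gather*}
e_tv_{\pm(t+1)}=v_{\pm t},\qquad f_tv_{\pm t}=v_{\pm(t+1)},\qquad \bar e_tv_{\pm(t+1)}=v_{\mp t},\qquad \bar h_tv_{\pm t}=v_{\mp t},\\
e_0v_{\pm1}=v_0,\qquad f_0v_0=v_1+v_{-1}.
\end{gather*}
Let $n_t$ be the projection onto the span of $v_{\pm t}$, for any level $t$. These operators act on $\mathbb V^{\otimes n}$ as derivations. For every coherent family $\Psi$,
\begin{equation}\label{e:act}
E_t\Psi(v)=\Psi(e_tv),\qquad F_t\Psi(v)=\Psi(f_tv),\qquad \mathsf N\Psi(v)=\Psi(v+\bar h_{1/2}v).
\end{equation}

\subsection{Local functors}
Let $\theta$ be a composition of translation functors and of the functors above, going from the block of a dominant weight $\lambda$ to that of a dominant weight $\lambda'$. Call $\theta$ \emph{$I$-local} if there are integers $c_w$ such that $\theta\Psi(\lambda)=\sum_{w\in W_I}c_w\Psi(w\lambda')$ for all coherent families $\Psi$, and if the same holds for its adjoint $\theta^*$.

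\begin{lem}\label{l:local}
Let $\theta$ be $I$-local, and let $S$ be a simple module belonging to an $I$-piece $\mathcal P$. Suppose that every simple module belonging to $\mathcal P$ occurs at most once in $\theta S$. Then $\theta S$ is a direct sum of distinct simple modules belonging to $\mathcal P$. In particular, $\theta S=0$ if none occurs.
\end{lem}

\begin{proof}
Let $S'$ be a simple submodule of $\theta S$. Then $S'\preceq_I S$. By adjunction $S$ is a composition factor of $\theta^*S'$, so also $S\preceq_I S'$. Thus $S'$ belongs to $\mathcal P$ and occurs only once. The module $\theta S$ is self-dual, so $S'$ is also a quotient of it, and hence a direct summand. The socle of $\theta S$ is therefore a direct summand, and so is all of $\theta S$.
\end{proof}

By (C1), the multiplicities in the hypothesis can be computed in the Levi subalgebra. For $n\le N$, we let $W_n\subset W_N$ act on the last $n$ coordinates.

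\begin{lem}\label{l:van}
Let $x\in W_N$, and suppose that its restriction to $W_n$ has special bipartition $\sigma$. Then $\Psi_x(\nu,\xi)=0$ for all $\nu\in\Lambda_{N-n}$ and all $\xi\in\Lambda_n$ with $\|\xi\|<\|\mu_\sigma\|$.
\end{lem}

\begin{proof}
First let $\nu$ be strictly decreasing with large entries. Let $\xi^+$ be the dominant element of $W_n\xi$. By \eqref{e:van}, no element of the $W_n$-piece of $x$ survives at $(\nu,\xi^+)$. Take any product of wall-crossing functors for simple reflections in $W_n$, followed by translation to $(\nu,\xi^+)$. By Lemma \ref{l:local}, it kills the simple module indexed by $x$. Wall-crossing acts by $1+s$, and products of these elements span $\Z[W_n]$. Hence $\Psi_x(\nu,\xi)=0$.

This vanishing says that the coefficients $a_{x,y}$ sum to zero over each left coset of the stabilizer of $\xi$ in $W_n$. It therefore holds for every $\nu$.
\end{proof}

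\begin{lem}\label{l:CR}
Let $t>0$. Let $M$ be a direct sum of distinct simple modules belonging to a right cell $\R$, all with the same infinitesimal character. In type D, assume that this character has a zero coordinate. If $E_t^2M=0$, then $E_tM$ is a direct sum of distinct simple modules belonging to $\R$.
\end{lem}

\begin{proof}
Let $W_I$ be the symmetric group on the $d$ coordinates of the dominant weight that equal $t$ or $t+1$. The functor $E_t$ is $I$-local, and is given by the same formula as the corresponding functor $E$ for $\gl_d$.

For $\gl_d$, the following holds by \cite[Proposition 5.20 and Section 7.4]{CR}. If $S$ is simple and $E^2S=0$, then $ES$ is simple or zero. If it is nonzero, then $S$ is the socle of $FES$, and so is determined by $ES$.

Let $S$ be a summand of $M$, and let $S_I$ be the simple $\gl_d$-module indexed by its restriction. By (C1) and Lemma \ref{l:local} for $\gl_d$, we have $E^2S_I=0$. By (C1) and Lemma \ref{l:local} again, $E_tS$ is zero or a simple module in the $I$-piece of $S$. If two summands have the same nonzero image, they lie in the same piece. Their restrictions then have the same image, so the summands are isomorphic.
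\end{proof}

\subsection{The weight $\mu_\sigma^{(r)}$}

\begin{lem}\label{l:plus}
Let $\R$ be an ascending right cell with special bipartition $\sigma$, where $n\ge2$ in type D. Suppose that removing a box from row $2r$ of $\sigma$ gives a special bipartition. Let $S$ be a simple module belonging to $\R$, with infinitesimal character $\mu^+:=\mu_\sigma^{(r)}$. Assume that $r=0$ or $E_rS=0$.
\begin{itemize}
\item[(a)] We have $\rk S=1$.
\item[(b)] If $r>0$ and $z_{2r-1}=z_{2r}$, then there is only one such $S$.
\end{itemize}
\end{lem}

\begin{proof}
The hypothesis gives $z_{2r}>z_{2r+1}$. In type D it also implies that $\mu^+$ has a zero coordinate.

If $r=0$, then $d(\sigma,\mu^+)=1$. Suppose that $r>0$, and let $L_0$ be the simple module of Corollary \ref{c:free}. By Lemma \ref{l:van}, $E_rL_0=0$. Since $[e_r,f_r]=n_r-n_{r+1}$, the class of $E_rF_rL_0$ is $(\sigma_{2r-1}+\sigma_{2r}-\sigma_{2r+1}-\sigma_{2r+2})[L_0]$, which is nonzero. So some simple module at $\mu^+$ belongs to $\R$ and is not killed by $E_r$. Whether $E_r$ kills a module depends only on its annihilator, and is unaffected by the outer automorphism. By (N2) and Lemma \ref{l:tab}(b), we get $d(\sigma,\mu^+)=2$.

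In both cases we conclude the following.
\begin{itemize}
\item Every row of level $r$ ends in a removable box.
\item Up to the outer automorphism, $\Ann S$ is the only primitive ideal with bipartition $\sigma$ and infinitesimal character $\mu^+$ whose modules are killed by $E_r$. For $r=0$, the condition on $E_r$ is omitted.
\end{itemize}

By the first point, removing one box from each of the rows $0,\dots,2r$ gives a special bipartition $\sigma''$. By Proposition \ref{p:anchor}, there is a simple highest weight module $L''$ for $\g_{n-2r-1}$ with bipartition $\sigma''$, infinitesimal character $\mu_{\sigma''}$, and completely prime annihilator. (If this Lie algebra is $0$ or $\so_2$, take the trivial module.) Let $\chi$ be the character of $\gl_{2r+1}$ with infinitesimal character $(r+1,r,\dots,1-r)$, and let $M$ be the module parabolically induced from $\chi\otimes L''$.

The ideal $\Ann M$ is completely prime \cite{Co}. It has infinitesimal character $\mu^+$ by \eqref{e:string}, so it is primitive. Its orbit is the induced orbit, which has bipartition $\sigma$.

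For $r>0$ we claim that $E_rM=0$. The tensor product of $M$ with the standard representation is filtered by three induced modules. In two of them, either the first entry $r+1$ of the string becomes $r+2$, or the last entry $1-r$ becomes $-r$. These do not contribute to $E_rM$. The third contributes the module induced from $\chi\otimes E_rL''$, which is zero by Lemma \ref{l:van}.

So $\Ann S$ equals $\Ann M$ up to the outer automorphism, and has Goldie rank one. Part (a) follows from Corollary \ref{c:free}.

For (b), suppose that a swap $\tau\ne\sigma$ has $d(\tau,\mu^+)\ne0$. By Lemma \ref{l:tab}(a), $\mu_\tau=\mu^+$, so the only nontrivial exchange is at level $r$. The entries of $\tau$ in positions $2r-1$ and $2r+1$ are then equal, which is impossible. By (N1), exactly two simple modules at $\mu^+$ belong to $\R$. One of them is not killed by $E_r$.
\end{proof}

\subsection{Changing a sign}
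For a level $r>0$, put
\[
\vartheta_r:=\begin{cases}
e_r\cdots e_1e_0\,f_0f_1\cdots f_{r-1},&\text{in types C and D};\\
e_r\cdots e_{1/2}\,(1+\bar h_{1/2})\,f_{1/2}\cdots f_{r-1},&\text{in type B}.
\end{cases}
\]
By \eqref{e:act}, $\vartheta_r$ is induced by a composition of the functors $E_t$, $F_t$ and $\mathsf N$.

\begin{lem}\label{l:sign}
Let $K\subset\mathbb V^{\otimes n}$ be a subspace stable under all $n_t$, under $e_t$ and $f_t$ for $t\le r$, and in type B under $\bar h_{1/2}$. Let $v=v_\xi$. Suppose that $e_tv\in K$ for $t\le r$, and that $\bar e_tv\in K$ for $0<t<r$. Then $\vartheta_rv\equiv\pm\bar e_rv\pmod K$.
\end{lem}

\begin{proof}
We have $[e_0,f_0]=2n_0-n_1-\bar h_1$, and for $t>0$,
\[
[e_t,f_t]=n_t-n_{t+1},\qquad[\bar h_t,e_t]=\bar e_t,\qquad[\bar e_t,f_t]=\bar h_t-\bar h_{t+1}.
\]
So $K$ is also stable under $\bar h_t$ for $0<t\le r$. For $s>t$, the operators $e_t$ and $\bar e_t$ commute with $f_s$, and $\bar h_t$ commutes with $e_s$.

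Put $w_t:=f_t\cdots f_{r-1}v$, with $w_r=v$. Then $e_tw_{t+1}\equiv0$ for $t<r$, and $\bar e_tw_{t+1}\equiv0$ for $0<t<r$. For $0<t\le r$, put
\[
Y_t:=e_r\cdots e_tw_t,\qquad X_t:=e_r\cdots e_t\bar h_tw_t.
\]
We have $Y_r\equiv0$, and $Y_t$ is congruent to a multiple of $Y_{t+1}$. So all $Y_t\equiv0$. Next, $X_r=\bar h_re_rv-\bar e_rv\equiv-\bar e_rv$. For $0<t<r$ and $w=w_{t+1}$,
\[
e_t\bar h_tf_tw=\bar h_te_tf_tw-\bar e_tf_tw\equiv c\,\bar h_tw+\bar h_{t+1}w
\]
for some scalar $c$. Applying $e_r\cdots e_{t+1}$ gives $X_t\equiv c\,\bar h_tY_{t+1}+X_{t+1}\equiv X_{t+1}$.

Finally, $\vartheta_rv=Y_{1/2}+X_{1/2}$ in type B, and $\vartheta_rv\equiv c'Y_1-X_1$ for some scalar $c'$ in types C and D.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{s:proof}

We first justify Definition \ref{d:mu}. From now on $n\ge1$, and $n\ge2$ in type D, whenever we restrict to $W_{n-1}$.

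\begin{lem}\label{l:res}
Let $\R$ be an ascending right cell with special bipartition $\sigma$, and let $x\in\R$. Let $\R'$ be the right cell of the restriction of $x$ to $W_{n-1}$, with special bipartition $\sigma'$. Then $\sigma'$ is obtained from $\sigma$ by removing a box from some row $k$. Let $r$ be the level of this box. Then $\R'$ is ascending, unless $r>0$, $k=2r$ and $z_{2r-1}=z_{2r}$.
\end{lem}

\begin{proof}
By (C1), $\widehat{\R'}$ is contained in the restriction of $\widehat\R$ to $\hW_{n-1}$. So the sequence of each constituent of $\widehat{\R'}$ is obtained from a swap of $\sigma$ by lowering one entry by $1$. All constituents have the same multiset, so the lowered entry always has the same value $v$.

Let $k$ be the last index with $z_k=v$. The sequence of $\sigma'$ is weakly decreasing, so it is obtained from that of $\sigma$ by lowering $z_k$. The value $v$ occurs only in position $k$, and possibly in position $k-1$. Outside the stated exception, these positions lie in a single exchangeable pair, or consist of the unpaired position $0$ in type B. Every constituent of $\widehat{\R'}$ is then a swap of $\sigma'$.
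\end{proof}

Every left cell meets every right cell of its two-sided cell. By Lemmas \ref{l:asc} and \ref{l:res}, $\mu_\Gamma$ is therefore well defined, and it lies in $\hW\mu_{\sigma(\Gamma)}$. Theorem \ref{B} is part (a) of the next proposition. Part (b) is what makes the induction work.

\begin{prop}\label{p:main}
Let $\Gamma$ be a left cell of $W_n$.
\begin{itemize}
\item[(a)] We have $p_\Gamma(\mu_\Gamma)=\pm1$.
\item[(b)] There are a regular dominant $\lambda\in\Lambda_n$ and a composition $\Theta$ of the functors $E_t$, $F_t$, $\mathsf N$ with the following property. Let $N\ge n$, let $x\in W_N$ restrict to an element of $\Gamma$, and let $\nu\in\Lambda_{N-n}$ be strictly decreasing with sufficiently large entries. Then
\[
\Psi_x(\nu,\mu_\Gamma)=\pm[\Theta L(x(\nu,\lambda))].
\]
\end{itemize}
\end{prop}

Note that for large $\nu$, the functor $\Theta$ is local for $W_n\subset W_N$.

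\begin{proof}
In the initial cases of Definition \ref{d:mu}, we have $p_\Gamma=1$. We take $\lambda=\mu_\Gamma$ and $\Theta=\mathrm{id}$.

For the inductive step, let $\mu':=\mu_{\Gamma'}$, and let $\lambda'$ and $\Theta'$ be given by the proposition for $\Gamma'$. Let $\sigma,\sigma',k,r$ be as in Lemma \ref{l:res}. Fix a large level $T$, and put $\lambda:=(T,\lambda')$.

\smallskip
\emph{Step 1: lowering the first coordinate.}
Let $N,x,\nu$ be as in (b). By Lemma \ref{l:van}, applied to $W_{n-1}$,
\begin{equation}\label{e:inner}
\Psi_x(\nu,t,\xi)=0\qquad\text{for all }t\in\Lambda_1\text{ and all }\xi\text{ with }\|\xi\|<\|\mu'\|.
\end{equation}
So when $e_t$ is applied to $v_{(t+1,\mu')}$, only the term $v_{(t,\mu')}$ contributes to $\Psi_x$. For every level $t\le T$, we obtain
\begin{equation}\label{e:Mt}
\Psi_x(\nu,t,\mu')=\pm[M_t],\qquad\text{where }\ M_t:=E_t\cdots E_{T-1}\Theta'L(x(\nu,\lambda)).
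\end{equation}
Likewise $E_t^2M_{t+1}=0$.

\smallskip
\emph{Step 2: multiplicities.}
Now take $N=n$ and $x\in\Gamma\cap\R$, with $\R$ ascending. Let $x'\in\Gamma'\cap\R'$ be its restriction. By the inductive hypothesis and Proposition \ref{p:rank}, the part of $\Theta'L(x'\lambda')$ belonging to $\R'$ is nonzero and multiplicity free. (This is trivial in the initial cases.) By (C1) and Lemma \ref{l:local}, $M_T$ is a nonzero direct sum of distinct simple modules belonging to $\R$. If $\R'$ is ascending, then $M_T$ is simple by Corollary \ref{c:free}.

By Lemma \ref{l:CR}, for every level $t$ with $0<t\le T$, the module $M_t$ is a direct sum of distinct simple modules belonging to $\R$. If $\R'$ is ascending, it is simple or zero.

\smallskip
\emph{Step 3: a polynomial in one variable.}
Put $q(t):=p_\Gamma(t,\mu')$. By Corollary \ref{c:free}, $|q(t)|=\rk M_t$ for all levels $t\le T$. In particular $q\ne0$.

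Let $m=\deg p_\Gamma$, so that $m(x')=m-k$. By (C2), no constituent of the $W_{n-1}$-module generated by $p_\Gamma=\rk\Psi_x$ occurs in polynomials of degree less than $m-k$. The coefficient of $\xi_1^j$ in $p_\Gamma$ has degree $m-j$, so it vanishes for $j>k$. Hence $\deg q\le k\le2r$. By \eqref{e:van}, $q$ vanishes at all $t\in\Lambda_1$ with $|t|<r$.

\smallskip
\emph{Step 4: the case where $r>0$ and $q(r)\ne0$.}
Here $\mu_\Gamma=(r,\mu')$. The module $M_r$ is a nonzero direct sum of distinct simple modules at $\mu_\sigma$ belonging to $\R$. By Corollary \ref{c:free}, $\rk M_r=1$. This proves (a), and \eqref{e:Mt} proves (b).

\smallskip
\emph{Step 5: the case where $r=0$ or $q(r)=0$.}
Here $\mu_\Gamma=(-r,\mu')$. The polynomial $q$ has the $2r$ zeros $1-r,\dots,r$. Therefore $k=2r$ and
\[
q(t)=c\binom{t+r-1}{2r},\qquad c=q(r+1)\ne0.
\]
In particular $q(-r)=\pm c$.

If $r>0$, then $E_rM_{r+1}=M_r=0$. So Lemma \ref{l:plus} applies to each summand of $M_{r+1}$. If $\R'$ is ascending, then $M_{r+1}$ is simple by Step 2. If not, then $r>0$ and $z_{2r-1}=z_{2r}$ by Lemma \ref{l:res}, and $M_{r+1}$ is simple by Lemma \ref{l:plus}(b). In both cases, Lemma \ref{l:plus}(a) gives $|c|=\rk M_{r+1}=1$. This proves (a).

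If $r=0$, then (b) is \eqref{e:Mt}. Suppose that $r>0$, and return to general $N,x,\nu$. Let $x_n\in\Gamma$ be the restriction of $x$ to $W_n$. Since $q(r)=0$, Proposition \ref{p:rank}(a) shows that the module $M_r$ formed from $x_n$ has no composition factor in the right cell of $x_n$. By (C1) and Lemma \ref{l:local}, the module $M_r$ formed from $x$ is zero. Thus $\Psi_x(\nu,r,\mu')=0$.

Consider the span of those $v_\xi$ whose coordinates have absolute value at most $T$. Let $K$ be the kernel of $v\mapsto\Psi_x(v_\nu\otimes v)$ on this span. By \eqref{e:act}, $K$ has the stability properties required in Lemma \ref{l:sign}. The vector $v=v_{(r+1,\mu')}$ satisfies the hypotheses of that lemma, by \eqref{e:inner} and the vanishing just proved. Also $\bar e_rv\equiv v_{(-r,\mu')}$ by \eqref{e:inner}. Hence $\pm\Psi_x(\nu,-r,\mu')$ is the class of the module obtained from $M_{r+1}$ by the functor that induces $\vartheta_r$. This proves (b).
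\end{proof}

If $p_\Gamma$ is constant, it is positive, and so equals $1$ by Theorem \ref{B}. Otherwise $\Gamma$ has a nonempty $\tau$-invariant, so some simple reflection changes the sign of $p_\Gamma$. In both cases $p_\Gamma$ takes the value $1$. This completes the proof of Theorem \ref{A}.

\section{Theta lifting in the stable range and proof of Theorem \ref{C}}\label{s:theta}

As in \cite{BMSZ}, we use the dual pair $(\mathrm{Sp}_{2n}(\C),\mathrm O_{2n+2a+1}(\C))$ with $a\ge n$. Put $\rho_a:=(a-\half,\dots,\frac32,\half)$, and write $\Dim$ for the Gelfand--Kirillov dimension.

\begin{prop}\label{p:theta}
Let $R$ be a primitive quotient of $\U(\fsp_{2n})$ with infinitesimal character $\lambda$. Then $\U(\so_{2n+2a+1})$ has a primitive quotient $\widetilde R$ with infinitesimal character $(\lambda,\rho_a)$, with the same Goldie rank as $R$, and with $\Dim\widetilde R=\Dim R+4an$.
\end{prop}

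\begin{proof}
Let $V_1$ and $V_2$ be the symplectic and orthogonal spaces, and put $G=\mathrm{Sp}(V_1)$ and $\g=\fsp(V_1)$. Let $\mathbb A$ be the Weyl algebra of $V_1\otimes V_2$. Form the reduction for the diagonal action,
\[
\mathcal B:=\bigl((\mathbb A\otimes R)/(\mathbb A\otimes R)\g\bigr)^G.
\]
The algebra $\mathbb A^G$ maps onto $\mathcal B$, and $\U(\so(V_2))$ maps onto $\mathbb A^G$ \cite{Ho}. The center acts on $\mathcal B$ through $(\lambda,\rho_a)$ \cite{Pr}.

Since $a\ge n$, we may write $V_2=X\oplus V_3\oplus X^*$, with $X$ and $X^*$ isotropic of dimension $2n$. Then $\mathbb A=\mathcal D(Z)\otimes\mathbb A_3$, where $Z=\mathrm{Hom}(V_1,X)$, $\mathcal D$ denotes differential operators, and $\mathbb A_3$ is the Weyl algebra of $V_1\otimes V_3$. The isomorphisms in $Z$ form a principal $G$-bundle over the space of nondegenerate skew forms in $2n$ variables. This bundle is Zariski locally trivial. So there is a nonzero $c\in\C[Z]^G$ with $Z_c\cong G\times Y$, where $Y$ is a principal open subset of an affine space of dimension $n(2n-1)$.

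The operator $\operatorname{ad}c$ is locally nilpotent, so we may localize at $c$. This commutes with the reduction, and gives
\[
\mathcal B[c^{-1}]\cong\mathcal D(Y)\otimes\mathbb A_3\otimes R.
\]
For any skew field $\mathsf D$ over $\C$, the ring $\mathcal D(Y)\otimes\mathbb A_3\otimes\mathsf D$ is a Noetherian domain, as one sees from its associated graded ring. So $\mathcal B[c^{-1}]$ is prime and has the same Goldie rank as $R$.

Let $\widetilde R$ be the image of $\mathcal B$ in $\mathcal B[c^{-1}]$. These two rings have the same ring of fractions. Thus $\widetilde R$ is prime with the required Goldie rank, and it is primitive because it has an infinitesimal character. Localizing at $c$ does not change $\Dim$ \cite[Chapter 4]{KL}. Hence
\[
\Dim\widetilde R=2n(2n-1)+2n(2a+1-2n)+\Dim R=\Dim R+4an.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $p$ be a Goldie rank polynomial attached to $(\half+\Z)^n$, of degree $m$. The corresponding primitive quotients have dimension $2(n^2-m)$. Apply Proposition \ref{p:theta} to them, for all $\lambda\in(\half+\Z)^n$ with $\lambda_1>\dots>\lambda_n>a$. The weights $(\lambda,\rho_a)$ are regular, dominant and integral in type $\mathrm B_{n+a}$. For a Zariski dense set of these $\lambda$, the lifts lie in one and the same left cell $\widetilde\Gamma$. Therefore
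\begin{equation}\label{e:lift}
p_{\widetilde\Gamma}(\lambda,\rho_a)=p(\lambda)
\end{equation}
as polynomials in $\lambda$. Moreover $\deg p_{\widetilde\Gamma}=(n+a)^2-(n^2-m)-2an=m+a^2$.

We claim that $p_{\widetilde\Gamma}$ is anti-invariant under $W_a$. By \cite{J84,J89},
\[
p_{\widetilde\Gamma}(\xi)=\sum_Cn_C\int_Cc_1(\mathcal L_\xi)^{m+a^2}\qquad\text{with all }n_C>0.
\]
Here $C$ runs over some components of a Springer fiber, each of dimension $m+a^2$, and the line bundle $\mathcal L_\xi$ is ample for regular dominant $\xi$.

Let $\pi$ be the projection to the partial flag variety defined by $W_a$. Its fibers have dimension $a^2$. Fix $\lambda$ as above, and $\lambda_0\in\Z^n$ strictly decreasing and positive. Then $\mathcal L_{(\lambda_0,0)}$ is the pullback under $\pi$ of an ample line bundle. At $\xi=(\lambda+s\lambda_0,\rho_a)$, the integral over $C$ is thus a polynomial in $s$ of degree $\dim\pi(C)$, with positive leading coefficient. By \eqref{e:lift}, $\dim\pi(C)\le m$ for every $C$. So each $C$ is a union of fibers of $\pi$, and each integral is anti-invariant under $W_a$. This proves the claim.

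It follows that $\widetilde\Gamma$ survives on none of the walls of $W_a$. Its restriction to $W_a$ is then the cell of the finite-dimensional modules, whose special representation is the sign character. By Definition \ref{d:mu}, we have $\mu_{\widetilde\Gamma}=(\mu,w\rho_a)$ for some $\mu\in(\half+\Z)^n$ and $w\in W_a$. Theorem \ref{B} and \eqref{e:lift} give
\[
p(\mu)=\pm p_{\widetilde\Gamma}(\mu_{\widetilde\Gamma})=\pm1.
\]
As in the proof of Theorem \ref{A}, either $p$ is the constant $1$, or a reflection in the integral Weyl group changes its sign. This proves the theorem.
\end{proof}

\end{document}
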